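\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,amscd}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}
\newcommand{\calV}{\mathcal V}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Hol}{\Emb^{\mathrm{hol}}}
\newcommand{\Form}{\Emb^{\mathrm{form}}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\ET}{\operatorname{T}}
\newcommand{\Conf}{\operatorname{C}}
\newcommand{\colim}{\operatorname*{colim}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
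\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On the homology of spaces of algebraic embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Segal's theorem says that holomorphic maps of high degree into projective space approximate continuous maps. We prove the corresponding theorem for embeddings. Let $X$ be a smooth projective variety of dimension $m$, and let $n\ge 2m+1$. Our first result identifies the integral homology of the space of holomorphic embeddings $X\to\PP^n$, in a range that grows linearly with the degree, with that of a space of smooth embeddings. Our second result says that for $n\ge3$ the Hilbert scheme of smooth curves of genus $g$ and degree $d$ in $\PP^n$ has the homology of the space of symplectic surfaces, in a range that grows linearly with $d-2g$. Both results extend to toric targets. The proof carries the method of cross-effects and filtration by cardinality from manifold calculus over to holomorphic sections.
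\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $X$ be a smooth connected complex projective variety of dimension $m\geq 1$, and let $\alpha\in\HH^2(X;\Z)$. We write $\Hol_\alpha(X,\PP^n)$ for the space of holomorphic embeddings $X\to\PP^n$ that pull the hyperplane class back to $\alpha$. We ask what the homology of this space becomes as $\alpha$ grows.

For the space of all holomorphic maps the answer is known: it approximates the space of continuous maps. This is due to Segal when $X$ is a curve \cite{Segal}, to Mostovoy when $X$ is a projective space \cite{Mostovoy}, and to Aumonier in general \cite{AumonierMaps}. Guest treated rational curves in toric varieties \cite{Guest}. Aumonier's h-principle \cite{AumonierH} also allows conditions on jets, such as being an immersion. Injectivity is a condition on pairs of points, and it falls outside these theorems. General position compares embeddings with all maps only in degrees below $2n-4m-1$, however large $\alpha$ is. For curves in $\PP^3$ this is a statement about $\HH_0$.

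The space that plays the role of continuous maps is the following. A \emph{formally holomorphic embedding} is a smooth embedding $f\colon X\to\PP^n$ together with a path $\phi_t\colon TX\to f^*T\PP^n$, $0\le t\le1$, of injective real linear bundle maps, such that $\phi_0=df$ and $\phi_1$ is complex linear. These form a space $\Form_\alpha(X,\PP^n)$, which depends only on the almost complex manifold underlying $X$ and on $\alpha$. A holomorphic embedding gives a point of it, with the constant path.

Call $\alpha$ \emph{$K$-ample} if it is the Chern class of some holomorphic line bundle, if all such line bundles have the same number of sections, and if the sections of each take arbitrary $1$-jets at any $K$ distinct points. Every multiple $e\cdot c_1(H)$ of a very ample class is $K$-ample for some $K\ge e/2-\mathrm{const}$, once $e$ is large. Call a map \emph{homologically $r$-connected} if it is an isomorphism on integral homology below degree $r$ and a surjection in degree $r$. Our first main result is contained in Theorem~\ref{thm: main}.

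\begin{theorem}\label{thm: first}
Suppose that $n\ge2m+1$ and that $\alpha$ is $K$-ample, with $K\ge2$. Then the map
\[
\Hol_\alpha(X,\PP^n)\longrightarrow\Form_\alpha(X,\PP^n)
\]
is homologically $r$-connected, where $r=(2n-4m-1)\lfloor K/2\rfloor-2$. If $n\ge2m+2$, then it is $r$-connected.
\end{theorem}

The inequality $n\ge2m+1$ is the one under which a general projection of a projective embedding of $X$ to $\PP^n$ is again an embedding.

When $X$ is a curve we can let its complex structure vary, and the formal datum can be given a geometric meaning. Let $\calH_{d,g,n}$ be the space of smooth connected algebraic curves of degree $d$ and genus $g$ in $\PP^n$, an open subset of the Hilbert scheme. Let $\calS_{d,g,n}$ be the space of smooth closed connected surfaces of degree $d$ and genus $g$ in $\PP^n$ on which the Fubini--Study form is nondegenerate. Our second main result is contained in Theorem~\ref{thm: curves}.

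\begin{theorem}\label{thm: second}
Suppose that $n\ge3$ and $d\ge2g+3$. Then the inclusion
\[
\calH_{d,g,n}\longrightarrow\calS_{d,g,n}
\]
is homologically $r$-connected, where $r=(2n-5)\lfloor(d-2g+1)/4\rfloor-2$. If $n\ge4$, then it is $r$-connected.
\end{theorem}

For $n=2$, the question whether this inclusion is onto on path components is the symplectic isotopy problem; see \cite{SiebertTian}. Theorem~\ref{thm: second} answers the analogous question for families of curves in higher dimensional projective spaces, in a stable range.

The plan of the proof comes from the work of Arone and Turchin on spaces of long embeddings \cite{AT}. They replace the chains on a space of embeddings by an object assembled from finite subsets of the source. They filter it by cardinality and describe the layers through the cross-effects of Pirashvili \cite{Pirashvili}. Only partitions without singletons contribute to a cross-effect. Such a partition of excess $e$ involves at most $2e$ points, and this produces a vanishing line.

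An object of this kind sees a map only through its $1$-jets at finitely many points, where holomorphic and smooth sections are equally flexible. It should therefore serve both sides of Theorem~\ref{thm: first}. The difficulty is convergence. The proofs for smooth embeddings \cite{WeissEmb,WeissHomol} cut the source into handles, and this is not available for holomorphic sections on a compact variety. We instead build the truncated object as a space lying over the space of sections. We then obtain convergence from the cross-effects by counting dimensions. In terms of real dimensions our hypothesis reads $2n>2(2m)+1$, which is the hypothesis in \cite{AT}. We use the method of that paper, but none of its theorems.

\begin{remark}
Several other ingredients are borrowed. Resolving a discriminant and applying duality is the method of Vassiliev \cite{Vassiliev}, who also used it for real polynomial knots \cite{VassilievPoly}. Truncating the resolution, and comparing holomorphic with smooth sections by polynomial approximation, follows \cite{Mostovoy,AumonierH}. Organizing inclusion--exclusion over a space of finite subsets is familiar from \cite{BD}, and closely related constructions are used for spaces of curves in \cite{DT}. The arithmetic counterpart of our question, on the density of embeddings over a finite field, was studied by Nguyen \cite{Nguyen} using Poonen's sieve \cite{Poonen}. We know of no earlier proof of Theorem~\ref{thm: first} or Theorem~\ref{thm: second}. Both are comparison theorems. They reduce the algebraic problem to one about smooth embeddings, to which manifold calculus applies, but we do not compute the resulting groups here.
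\end{remark}

\subsubsection*{A section by section outline of the paper}
In Section~\ref{sec: sections} we state the general theorem and express embeddings through sections of a vector bundle. In Section~\ref{sec: finite} we reduce to finite dimensional spaces of sections. Section~\ref{sec: cross} computes the cross-effects and bounds the dimension of their supports. In Section~\ref{sec: model} we construct the truncated model and prove that it converges. In Section~\ref{sec: comparison} we show that holomorphic and smooth sections have the same model, and deduce the main theorem. Section~\ref{sec: curves} is about curves.

\section{Embeddings as sections}\label{sec: sections}
Let $Y$ be a smooth projective toric variety of complex dimension $n$. By \cite{Cox} there is a principal bundle $Y^\circ\to Y$ whose structure group is a complex torus $T$. Here $Y^\circ\subset\C^N$ is the complement of a union of coordinate subspaces, and $T$ acts diagonally. Let $z\ge2$ be the least complex codimension of these subspaces, and let $\mathfrak t$ be the Lie algebra of $T$. For $Y=\PP^n$ we have $T=\C^*$ and $N=z=n+1$.

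Let $X$ be a closed connected manifold of real dimension $2m$, with a space $\calJ$ of complex structures. We treat two cases together:
\begin{itemize}
\item[(I)] $X$ is a smooth projective variety, and $\calJ$ consists of its given complex structure;
\item[(II)] $X$ is an oriented surface, and $\calJ$ consists of all complex structures inducing its orientation.
\end{itemize}
Throughout the paper we set
\[
c=\min(2n-4m-1,\;2z-2m-1)
\]
and assume that $c\ge1$. For $Y=\PP^n$ we have $c=2n-4m-1$. For $m=1$ the assumption just says that $n\ge3$.

Fix a smooth principal $T$-bundle $P$ over $X$. Let $\Hol_P$ be the space of pairs $(j,f)$, where $j\in\calJ$ and $f\colon X\to Y$ is a $j$-holomorphic embedding with $f^*Y^\circ\cong P$ as smooth bundles. Let $\Form_P$ be the space of triples $(j,f,\phi)$, where $(f,\phi)$ is a formally $j$-holomorphic embedding with $f^*Y^\circ\cong P$. Paths are smooth, and all function spaces carry the $C^\infty$ topology.

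Put $E=P\times_T\C^N$ and $E^\circ=P\times_TY^\circ$. Let $\calC$ be the space of pairs $b=(j,\nabla)$, where $j\in\calJ$ and $\nabla$ is a connection on $P$ whose curvature has no component of type $(0,2)$. Such a pair makes $E$ a holomorphic bundle. We write $V_b$ for its space of holomorphic sections.

\begin{definition}
The bundle $P$ is \emph{$K$-ample} if $\calC$ is nonempty, the dimension of $V_b$ does not depend on $b$, and for every $b$ the elements of $V_b$ take arbitrary holomorphic $1$-jets at any $K$ distinct points.
\end{definition}

\begin{examples}\label{ex: ample}
(a) Let $X$ be a surface of genus $g$. Then $E$ is a sum of $N$ line bundles. If each has degree at least $2g-1+2K$, then $P$ is $K$-ample, by the Riemann--Roch theorem.

(b) In case (I), let $Y=\PP^n$ and let $H$ be very ample. Since $\operatorname{Pic}^0(X)$ is projective, there is an $e_0$ such that $M\otimes H^e$ is globally generated and has no higher cohomology, for all $M\in\operatorname{Pic}^0(X)$ and $e\ge e_0$. The class $e\cdot c_1(H)$ is then $K$-ample for $e\ge e_0+2K-1$. Indeed, given a point $x$ of a $K$-element set, take the product of the squares of linear forms that vanish at the other points but not at $x$. Multiply it by an arbitrary linear form, and by a section of $M\otimes H^{e-2K+1}$ that does not vanish at $x$. These sections have arbitrary $1$-jet at $x$ and zero $1$-jet at the other points.
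\end{examples}

\begin{theorem}\label{thm: main}
Suppose that $P$ is $K$-ample with $K\ge2$, and put $r=c\lfloor K/2\rfloor-2$. Then $\Hol_P\to\Form_P$ is homologically $r$-connected. If $c\ge3$, then it is $r$-connected.
\end{theorem}

Theorem~\ref{thm: first} is case (I) with $Y=\PP^n$. From now on we assume the hypotheses of Theorem~\ref{thm: main}.

For $b=(j,\nabla)$, let $\calV_b$ be the vector space of pairs $a=(s,\beta)$ of the following kind. The first entry is a smooth section of $E$. The second is a smooth path $\beta_t\colon TX\to E$ of real linear bundle maps, such that $\beta_0=\nabla s$ and $\beta_1$ is complex linear. If $s$ is holomorphic then $\nabla s$ is complex linear, so constant paths give an inclusion $V_b\subset\calV_b$.

Wherever $s(x)\in E^\circ$, the section $s$ defines a point $f(x)\in Y$, and $T_{f(x)}Y=E_x/\mathfrak t\cdot s(x)$. Under this identification $df$ is the reduction of $\nabla s$.

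\begin{definition}
A point $x\in X$ is \emph{regular} for $a=(s,\beta)$ if $s(x)\in E^\circ$ and the map $\beta_t(x)\colon T_xX\to E_x/\mathfrak t\cdot s(x)$ is injective for all $t\in[0,1]$. Otherwise it is \emph{singular}. A subset $S\subset X$ is \emph{good} for $a$ if all its points are regular and $f$ is injective on $S$. Otherwise it is \emph{bad}.
\end{definition}

A set is bad exactly when it has a bad subset with one or two elements.

\begin{lemma}\label{lem: closed}
The set of $(b,a,x,y)$ for which $\{x,y\}$ is bad for $a\in\calV_b$ is closed. Here $x=y$ is allowed.
\end{lemma}
\begin{proof}
A limit of singular points is singular, because $[0,1]$ and the unit sphere bundle of $X$ are compact. Now let $(b_i,a_i,x_i,y_i)$ converge to $(b,a,x,y)$, with $x_i\ne y_i$ and $f_i(x_i)=f_i(y_i)$. Suppose that $x$ and $y$ are regular. If $x\ne y$, then $f(x)=f(y)$, so $\{x,y\}$ is bad. If $x=y$, then $df(x)$ is injective, because $\beta_0=\nabla s$. The maps $f_i$ converge to $f$ in the $C^1$ topology near $x$. They are therefore eventually injective on a fixed neighborhood of $x$, which is a contradiction.
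\end{proof}

Let $\calE$ be the space of pairs $(b,a)$, with $a\in\calV_b$, such that $X$ is good for $a$. Let $\calU\subset\calE$ be the subspace where $a\in V_b$. Most of our work goes into comparing $\calU$ with $\calE$.

\section{Finite dimensional spaces of sections}\label{sec: finite}
Choose a point of $\calC$, with complex structure $j_0$. It gives $X$ and $P$ real analytic structures. We will use the fact that analytic sections of an analytic vector bundle on $X$ are dense among smooth ones \cite{Grauert}. In particular, the chosen holomorphic structure on $P$ is induced by an analytic connection $\nabla_0$.

Taking $(j_0,\nabla_0)$ as origin, $\calC$ is a convex open subset of a Fr\'echet space in which the analytic elements are dense. In case (II) this is seen by describing $j$ through its Beltrami coefficient. In case (I), $\calC$ is the space of $\mathfrak t$-valued $1$-forms whose $(0,1)$-part is $\bar\partial$-closed. By Hodge theory, that part is the sum of an antiholomorphic form and $\bar\partial$ of a function, and density follows.

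The spaces $V_b$ are the kernels of a continuous family of operators with injective symbol, and they have constant dimension. So they form a vector bundle $V$ over $\calC$, which we trivialize. If $b$ is analytic then so are the elements of $V_b$, by elliptic regularity.

The spaces $\calV_b$ form a trivial bundle too. Each element can be written uniquely as
\begin{equation}\label{eq: coordinates}
\beta_t=(1-t)\nabla s+\tfrac t2(\eta-i\eta j)+t(1-t)\gamma_t,
\end{equation}
where $\eta\colon TX\to E$ is complex linear for $j_0$ and $\gamma$ is an arbitrary smooth path of real linear maps. In case (II) this uses that $j$ and $j_0$ induce the same orientation, so that a nonzero map cannot be both $j_0$-linear and $j$-antilinear. We use the coordinates $(s,\eta,\gamma)$ to identify every $\calV_b$ with one Fr\'echet space $\calV$. By Lemma~\ref{lem: closed} and the compactness of $X$, the subsets $\calE\subset\calC\times\calV$ and $\calU\subset V$ are open.

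For $\nu\ge0$, let $J^\nu_x$ be the space of pairs $(v,\beta)$, where $v\in E_x$ and $\beta_t\colon T_xX\to E_x$ is a path of real linear maps, polynomial of degree at most $\nu$ in $t$, with $\beta_1$ complex linear. It depends on $b$, which we leave out of the notation. The space $J^0_x$ is that of holomorphic $1$-jets at $x$.

Let $F\subset\calV$ be a finite dimensional real subspace of analytic elements. We call $F$ \emph{full of order $\nu$}, where $\nu\ge2$, if two conditions hold. First, every $\gamma$ that occurs is polynomial of degree at most $\nu-2$ in $t$. Second, at any $K$ distinct points one can prescribe arbitrarily the $1$-jet of $s$ and the values of $\eta$ and of the coefficients of $\gamma$.

Full subspaces of every order exist. To construct one, embed $X$ analytically in a Euclidean space, and choose finitely many analytic sections that span the relevant bundles. Multiply them by all polynomials of degree at most $2K-1$. Interpolation works as in Example~\ref{ex: ample}(b), with squared distance functions in place of squares of linear forms. It follows that the full subspaces form a directed family whose union is dense in $\calV$.

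\begin{definition}
An \emph{approximation} is a vector bundle $A=V|_B\oplus F$ over $B$. Here $B$ is the intersection of $\calC$ with a finite dimensional linear space of analytic elements. The space $F$ is either zero, in which case we put $\nu=0$, or full of some order $\nu$. We regard $(v,w)\in A_b$ as the element $v+w$ of $\calV_b$. We write $U(A)\subset A$ for the open set of elements for which $X$ is good.
\end{definition}

The total space of $A$ is homeomorphic to a Euclidean space, and we orient it. By $K$-ampleness when $F=0$, and by \eqref{eq: coordinates} otherwise, evaluation
\begin{equation}\label{eq: onto}
A_b\longrightarrow\prod_{x\in S}J^\nu_x\qquad\text{is onto whenever }|S|\le K.
\end{equation}

\begin{lemma}\label{lem: colimit}
The natural maps
\[
\colim_B\HH_*\bigl(U(V|_B)\bigr)\to\HH_*(\calU),\qquad
\colim_{B,F}\HH_*\bigl(U(V|_B\oplus F)\bigr)\to\HH_*(\calE)
\]
are isomorphisms. If all the spaces $U(A)$ are simply connected, then so are $\calU$ and $\calE$.
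\end{lemma}
\begin{proof}
Let $O$ be an open subset of a Fr\'echet space, and consider a directed family of finite dimensional subspaces with dense union. A map from a finite polyhedron to $O$ can be deformed linearly to a piecewise linear map with vertices in that union. The same holds relative to a subpolyhedron on which the map is already of this form. So the homology and homotopy groups of $O$ are the colimits of those of its finite dimensional slices; compare \cite{Palais}.

Apply this to $\calU$, and to the open set
\[
\{(b,v,w)\in V\times\calV : (b,v+w)\in\calE\}.
\]
The latter is a vector bundle over $\calE$, so it is homotopy equivalent to $\calE$.
\end{proof}

\section{Cross-effects}\label{sec: cross}
Below, $\HH^*_c$ denotes integral sheaf cohomology with compact supports. All spaces to which we apply it are locally compact and finite dimensional. We use three standard tools \cite[Chapters II and III]{KS}: the long exact sequence of a closed subset, the Leray spectral sequence, and the base change formula $(R^qp_!\Z)_y=\HH_c^q(p^{-1}(y))$.

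Fix an approximation $A$ and a point $b\in B$. For $a\in A_b$ and a finite set $S\subset X$, define
\[
Q(a,S)=\bigl\{w\in(0,1]^S : w^{-1}(1)\text{ is good for }a\bigr\}.
\]
This space has one open cell of dimension $|S|-|S'|$ for each good subset $S'\subset S$. Its compactly supported cochain complex is thus the cross-effect at $S$ of the functor that is $\Z$ on good sets and $0$ on bad ones.

\begin{definition}
The fibers of $f$ partition the regular points of $S$ into \emph{blocks}. We call $S$ \emph{essential} for $a$ if no block is a singleton. The \emph{excess} of $S$ is $|S|$ minus the number of blocks.
\end{definition}

The empty set is essential. An essential set of excess $e$ has at most $2e$ points.

\begin{lemma}\label{lem: cross}
If $S$ is not essential, then $\HH^*_c(Q(a,S))=0$. If $S$ is essential of excess $e$, then $\HH^*_c(Q(a,S))$ is concentrated in degree $e$.
\end{lemma}
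\begin{proof}
A subset of $S$ is good when it has no singular point and meets each block at most once. So $Q(a,S)$ is a product. It has a factor $(0,1)$ for each singular point, and a factor
\[
Q_l=\{w\in(0,1]^l:\text{at most one coordinate equals }1\}
\]
for each block of size $l$. The space $Q_l$ is an open $l$-cell together with $l$ of its open facets. Its compactly supported cochain complex is $\Z^l\to\Z$, in degrees $l-1$ and $l$, and each summand maps isomorphically. Its cohomology is therefore $\Z^{l-1}$ in degree $l-1$, which vanishes for $l=1$. The K\"unneth formula finishes the proof.
\end{proof}

Let $\Conf_l(X)$ be the space of $l$-element subsets of $X$. The manifold $X$ is compact, and $b$ and the elements of $A_b$ are analytic. Hence the subsets of $A_b$ and of $\Conf_l(X)\times A_b$ that we define by conditions on singular points and blocks are definable in the o-minimal structure $\R_{\mathrm{an}}$. We use the following facts about definable sets \cite{vdDM}. They have a dimension, which does not increase under definable maps and is preserved by finite-to-one surjections. A set with fibers of dimension at most $p$ over a base of dimension $q$ has dimension at most $p+q$. Finally, a definable set has a finite stratification by manifolds, compatible with any finitely many definable subsets, whose strata can be ordered so that the successive unions are closed in it.

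\begin{lemma}\label{lem: dimension}
Let $I_{l,e}\subset\Conf_l(X)\times A_b$ be the set of $(S,a)$ such that $S$ is essential for $a$, of excess $e$. If $l\le K$, then
\[
\dim I_{l,e}\le\dim A_b-(c+1)e.
\]
\end{lemma}
\begin{proof}
We first bound the real codimension of the singular elements $(v,\beta)$ of $J^\nu_x$. The condition $v\notin E^\circ$ has codimension at least $2z$. Now fix $v\in E^\circ$, so that $\beta_t$ reduces to a map $\C^m\to\C^n$. At $t=1$, and for all $t$ if $\nu=0$, this is an arbitrary complex linear map. Failure of injectivity then has codimension $2(n-m+1)$. If $\nu>0$ and $t<1$ is fixed, it is an arbitrary real linear map, and failure of injectivity has codimension $2n-2m+1$. Letting $t$ vary lowers this by at most one. So the singular elements have codimension at least
\[
\min(2z,\,2n-2m)=2m+(c+1).
\]

The map $v\mapsto f(x)\in Y$ is a submersion. Hence the condition that $p\ge2$ given regular points lie in one block has codimension $2n(p-1)$. Since $p\le2(p-1)$, we have
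\[
2n(p-1)\ge2mp+(2n-4m)(p-1)\ge 2mp+(c+1)(p-1).
\]
A singular point contributes $1$ to the excess, and a block of size $p$ contributes $p-1$. By \eqref{eq: onto} the conditions for the different singular points and blocks are independent. So each fiber of $I_{l,e}\to\Conf_l(X)$ has codimension at least $2ml+(c+1)e$ in $A_b$. The base has dimension $2ml$.
\end{proof}

\section{The truncated model and its convergence}\label{sec: model}
Put $k=K-2$ and $\rho=c\lfloor K/2\rfloor$, so that $r=\rho-2$. Let $R_k$ be the set of functions $w\colon X\to[0,1]$ that are nonzero at no more than $k$ points. There is a surjection
\begin{equation}\label{eq: quotient}
(X\times[0,1])^k\longrightarrow R_k,\qquad (x_i,t_i)_i\longmapsto
\bigl(x\mapsto\max(\{0\}\cup\{t_i:x_i=x\})\bigr),
\end{equation}
and we give $R_k$ the quotient topology. Sending $w$ to the region under its graph embeds $R_k$ in the space of compact subsets of $X\times[0,1]$, with the Hausdorff metric. So $R_k$ is compact and metrizable. It is contractible, by scaling $w$ to zero.

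The space $R_k$ is filtered by cardinality: it contains closed subspaces $R_0\subset R_1\subset\dots\subset R_k$. The difference $R_l\setminus R_{l-1}$ is a bundle over $\Conf_l(X)$, with fiber $(0,1]^S$ over $S$.

\begin{definition}
For an approximation $A$, let
\[
W(A)=\{(w,a)\in R_k\times A : w^{-1}(1)\text{ is good for }a\},\qquad
\ET_h(A)=\HH_c^{\dim A-h}(W(A)).
\]
Here $\dim A$ is the dimension of the total space.
\end{definition}

The groups $\ET_*(A)$ play the role of the $k$-th stage of the homological Taylor tower. The set $W(A)$ is open in $R_k\times A$. Indeed, pull its complement back along \eqref{eq: quotient}. The result is the set where $t_i=t_{i'}=1$ and $\{x_i,x_{i'}\}$ is bad, for some $i$ and $i'$. This set is closed by Lemma~\ref{lem: closed}, and the product of \eqref{eq: quotient} with the identity of $A$ is a closed map.

The product $R_k\times U(A)$ is an open subset of $W(A)$. Poincar\'e duality and extension by zero give a map
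\begin{equation}\label{eq: comparison}
\HH_h(U(A))\cong\HH_c^{\dim A-h}(U(A))\cong\HH_c^{\dim A-h}(R_k\times U(A))\longrightarrow\ET_h(A).
\end{equation}

\begin{proposition}\label{prop: convergence}
The map \eqref{eq: comparison} is an isomorphism for $h\le r$.
\end{proposition}

For $a\in A_b$, let $D(a)\subset X$ consist of the singular points, together with the regular points that have the same image as some other regular point. This set may be infinite. It is empty exactly when $a\in U(A)$, and otherwise it is bad. Every essential set is contained in $D(a)$. Let $W_a\subset R_k$ be the fiber of $W(A)$ over $a$.

\begin{lemma}\label{lem: few}
If $0<|D(a)|\le k$, then $\HH_c^*(W_a)=0$.
\end{lemma}
\begin{proof}
Write $D=D(a)$, and let $W'\subset W_a$ be the closed subset of functions supported in $D$. The part of $W_a\setminus W'$ in $R_l\setminus R_{l-1}$ maps to the space of $S\in\Conf_l(X)$ with $S\not\subset D$, with fibers $Q(a,S)$. No such $S$ is essential. By Lemma~\ref{lem: cross} and the Leray spectral sequence, this part has vanishing $\HH_c^*$. Hence $\HH_c^*(W_a\setminus W')=0$.

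Since $|D|\le k$, we have $W'=[0,1]^D\setminus Z$, where $Z$ is the closed set of $w$ for which $w^{-1}(1)$ is bad. The set $Z$ contains the constant function $1$. It is star-shaped about that point, because a set containing a bad set is bad. Thus $\HH_c^*(W')=\HH^*([0,1]^D,Z)=0$.
\end{proof}

\begin{lemma}\label{lem: many}
For $l\le k$, let $I'_{l,e}\subset I_{l,e}$ be the set of $(S,a)$ with $|D(a)|>k$. If this set is nonempty, then
\[
\dim I'_{l,e}+e\le\dim A_b-\rho.
\]
\end{lemma}
\begin{proof}
Let $(S,a)\in I'_{l,e}$, and choose $x\in D(a)\setminus S$. If $x$ is singular, or has the same image as a regular point of $S$, add $x$ to $S$. Otherwise add $x$ together with a second regular point that has the same image. In both cases the new set is essential, and its excess is larger by one.

We can repeat this as long as the set has at most $k$ points. We arrive at an essential set $S'\supset S$ with $l'\in\{k+1,k+2\}$ points. Its excess $e'$ satisfies $e'\ge e$ and $2e'\ge l'\ge K-1$. In particular $e'\ge\lfloor K/2\rfloor$.

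So $I'_{l,e}$ is covered by the projections of finitely many definable sets of triples $(S\subset S',a)$, each finite-to-one over some $I_{l',e'}$ of this kind. Since $l'\le K$, Lemma~\ref{lem: dimension} applies, and
\[
\dim I_{l',e'}+e\le\dim A_b-ce'\le\dim A_b-\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: convergence}]
Let $\Sigma=A\setminus U(A)$. The complement of $R_k\times U(A)$ in $W(A)$ is the part $W|_\Sigma$ that lies over $\Sigma$. By the long exact sequence, it suffices to show that $\HH^i_c(W|_\Sigma)=0$ for $i>\dim A-\rho$. By the Leray spectral sequence over $B$, it suffices to show for each $b\in B$ that
\begin{equation}\label{eq: vanishing}
\HH^i_c(W|_{\Sigma_b})=0\qquad\text{for }i>\dim A_b-\rho.
\end{equation}

Stratify $\Sigma_b$ compatibly with the definable subset where $|D(a)|\le k$. It is enough to prove \eqref{eq: vanishing} with $\Sigma_b$ replaced by a single stratum $\sigma$. If $|D(a)|\le k$ on $\sigma$, then $\HH^*_c(W|_\sigma)=0$ by Lemma~\ref{lem: few}.

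Suppose that $|D(a)|>k$ on $\sigma$, and filter $W|_\sigma$ by cardinality. The $l$-th layer maps to $\Conf_l(X)\times\sigma$, with fibers $Q(a,S)$. Stratify $\Conf_l(X)\times\sigma$ compatibly with the sets $I_{l,e}$, and let $\tau$ be a stratum. If $\tau$ lies in no $I_{l,e}$, then its preimage has vanishing $\HH_c^*$, by Lemma~\ref{lem: cross}. Otherwise $\tau\subset I'_{l,e}$ for some $e$. By the same lemma its preimage then has vanishing $\HH^i_c$ for $i>\dim\tau+e$. Lemma~\ref{lem: many} now gives \eqref{eq: vanishing}.
\end{proof}

\section{From holomorphic sections to smooth sections}\label{sec: comparison}
Let $A=V|_B\oplus F$ be an approximation, and put $A^0=V|_B$ and $q=\dim F$. Then $A^0$ is also an approximation, and
\[
U(A^0)=U(A)\cap A^0,\qquad W(A^0)=W(A)\cap(R_k\times A^0).
\]
Orient $F$ compatibly with $A^0$ and $A$. The generator of $\HH^q(F,F\setminus0)$ pulls back to a morphism
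\[
\theta\colon\Z_{R_k\times A^0}[-q]\longrightarrow\Z_{R_k\times A}
\]
in the derived category of sheaves on $R_k\times A$. For every open subset $O\subset R_k\times A$ it induces a Gysin map $\HH_c^{*-q}(O\cap(R_k\times A^0))\to\HH_c^*(O)$, compatible with extension by zero. For an open subset of a Euclidean space and its intersection with a linear subspace, the Gysin map is Poincar\'e dual to the inclusion on homology. We therefore have a commutative square
\begin{equation}\label{eq: square}
\begin{CD}
\HH_h(U(A^0))@>>>\HH_h(U(A))\\
@VVV @VVV\\
\ET_h(A^0)@>\theta>>\ET_h(A).
\end{CD}
\end{equation}

\begin{proposition}\label{prop: local}
The bottom map in \eqref{eq: square} is an isomorphism for all $h$.
\end{proposition}
\begin{proof}
Project $W(A^0)$ and $W(A)$ to $R_k\times B$. By base change, it suffices to show that the Gysin map is an isomorphism on the fibers over each point $(w,b)$. Put $S=w^{-1}(1)$. The two fibers are the open subsets $O^0\subset V_b$ and $O\subset A_b$ of elements for which $S$ is good. By Poincar\'e duality, it suffices to show that $O^0\to O$ is a homotopy equivalence.

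Whether $S$ is good depends only on the image of an element in $\prod_{x\in S}J^\nu_x$. Let $G^\nu$ be the open subset of this product that corresponds to good elements. By \eqref{eq: onto}, the maps $O^0\to G^0$ and $O\to G^\nu$ are affine bundles. It remains to compare $G^0$ with $G^\nu$. The homotopy
\[
(v,\beta_t)\longmapsto(v,\beta_{t+u(1-t)}),\qquad0\le u\le1,
\]
preserves $v$, $\beta_1$, the bound on the degree in $t$, and regularity. It is a deformation retraction of $G^\nu$ onto $G^0$.
\end{proof}

\begin{proposition}\label{prop: sections}
The inclusion $\calU\to\calE$ is an isomorphism on $\HH_h$ for $h\le r$. If $c\ge3$, then both spaces are simply connected, and the inclusion is $r$-connected.
\end{proposition}
\begin{proof}
By Propositions~\ref{prop: convergence} and~\ref{prop: local}, the top map in \eqref{eq: square} is an isomorphism for $h\le r$. The first assertion follows from Lemma~\ref{lem: colimit}.

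An element of $A_b$ outside $U(A)$ has an essential set of excess $1$. By Lemma~\ref{lem: dimension}, these elements form a closed definable set of codimension at least $c+1$. If $c\ge3$, then the fibers of $U(A)\to B$ are simply connected, by general position. This map is the restriction of a trivial bundle to an open set, so it is a Serre microfibration. A Serre microfibration with simply connected fibers has simply connected homotopy fibers \cite[Proposition 2.6]{GRW}. Since $B$ is contractible, $U(A)$ is simply connected. Now apply Lemma~\ref{lem: colimit} and the relative Hurewicz theorem.
\end{proof}

We will use the following observation twice. Suppose a topological group $\Gamma$ acts on two spaces, and an equivariant map between them is homologically $r$-connected. Then so is the map of homotopy orbits, by the relative Serre spectral sequence over $B\Gamma$. The same holds for $r$-connected maps, because passing to homotopy orbits does not change homotopy fibers.

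\begin{proof}[Proof of Theorem~\ref{thm: main}]
The gauge group $\calG=C^\infty(X,T)$ of $P$ acts on $\calE$ and preserves $\calU$. There is a $\calG$-invariant map
\[
\calE\longrightarrow\Form_P,\qquad(j,\nabla,s,\beta)\longmapsto(j,f,\beta\bmod\mathfrak t\cdot s).
\]
A point over $(j,f,\phi)$ consists of three choices.
\begin{enumerate}
\item An isomorphism $P\cong f^*Y^\circ$. This is the same as a section $s$ of $E^\circ$ that induces $f$.
\item A connection on $f^*Y^\circ$ whose curvature has no $(0,2)$-part.
\item A lift $\beta$ of $\phi$ to $E$, with $\beta_0=\nabla s$ and $\beta_1$ complex linear.
\end{enumerate}
The first choice ranges over a $\calG$-torsor. The other two range over nonempty affine spaces; for the third, note that $\mathfrak t\cdot s$ is a complex subbundle of $E$. All three can be made continuously near a given $(j,f,\phi)$, since nearby maps pull $Y^\circ$ back to bundles that are identified by parallel transport. Hence $\calE\to\calE/\calG$ is a principal bundle, and $\calE/\calG\to\Form_P$ is a bundle with contractible fibers. So $\Form_P$ is weakly equivalent to the homotopy orbits $\calE_{h\calG}$.

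In the same way, a point of $\calU$ over $(j,f)\in\Hol_P$ consists of an isomorphism $P\cong f^*Y^\circ$ and a connection on $f^*Y^\circ$ that induces its holomorphic structure. So $\Hol_P\simeq\calU_{h\calG}$, compatibly with the maps to $\Form_P\simeq\calE_{h\calG}$. The theorem follows from Proposition~\ref{prop: sections} and the observation above.
\end{proof}

\section{The Hilbert scheme of smooth curves}\label{sec: curves}
Let $X$ be a closed oriented surface of genus $g$, let $n\ge3$, and let $\omega$ be a K\"ahler form on $Y$. Fix a class $\delta\in\HH_2(Y;\Z)$. The maps $X\to Y$ that represent $\delta$ are exactly those that pull $Y^\circ$ back to a certain bundle $P$. The degrees of the $N$ summands of $E$ are the intersection numbers of $\delta$ with the toric divisors. Let $d$ be the least of these numbers.

Let $\calH$ be the space of smooth connected algebraic curves of genus $g$ in $Y$ that represent $\delta$. Let $\calS$ be the space of closed connected symplectic surfaces of genus $g$ that represent $\delta$ when oriented by $\omega$. Both carry the $C^\infty$ topology on submanifolds. On $\calH$ this is the analytic topology of the Hilbert scheme.

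\begin{theorem}\label{thm: curves}
Suppose that $d\ge2g+3$, and put $r=c\lfloor(d-2g+1)/4\rfloor-2$. Then $\calH\to\calS$ is homologically $r$-connected. If $c\ge3$, then it is $r$-connected.
\end{theorem}

For $Y=\PP^n$ we have $c=2n-5$, and this is Theorem~\ref{thm: second}.

We need Gromov's h-principle for isosymplectic embeddings in codimension at least four, in its parametric form (\cite[Section 3.4.2]{Gromov}, \cite[Section 12.1]{EM}). In our case it reads as follows. Let $\mu$ be an area form on $X$ with $\int_X\mu=\omega(\delta)$. Consider the space of embeddings $f$ that represent $\delta$ and satisfy $f^*\omega=\mu$. Consider also the space of pairs $(f,\phi)$, where $f$ is any smooth embedding that represents $\delta$, and $\phi_t$ is a path of injective bundle maps over $f$ with $\phi_0=df$ and $\phi_1^*\omega=\mu$. Since $\dim_\R Y\ge6$, the inclusion of the first space in the second is a weak equivalence.

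\begin{proof}[Proof of Theorem~\ref{thm: curves}]
By Example~\ref{ex: ample}(a), $P$ is $K$-ample for $K=\lfloor(d-2g+1)/2\rfloor\ge2$. We apply Theorem~\ref{thm: main} in case (II). A generic element of $V_b$ is an embedding, by Lemma~\ref{lem: dimension}, so $\omega(\delta)>0$.

Let $\Emb^\omega$ be the space of embeddings that represent $\delta$ and satisfy $f^*\omega>0$. Let $\Emb^{\mathrm{form},\omega}$ be the space of pairs $(f,\phi)$ as above, with the last condition relaxed to $\phi_1^*\omega>0$. There is a commutative square
\[
\begin{CD}
\Hol_P@>>>\Form_P\\
@VVV @VVV\\
\Emb^\omega@>>>\Emb^{\mathrm{form},\omega},
\end{CD}
\]
in which the vertical maps forget $j$.

The bottom map is a weak equivalence. Indeed, Moser's argument deforms $\Emb^\omega$ into the subspace where $f^*\omega=\mu$. Rescaling $\phi_t$ deforms $\Emb^{\mathrm{form},\omega}$ into the subspace where $\phi_1^*\omega=\mu$. Gromov's theorem compares these two subspaces.

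The right map is also a weak equivalence. In $\Form_P$ the structure $j$ is determined by $\phi_1$. So this map is the inclusion of the pairs for which the image of $\phi_1$ is everywhere a complex line with its complex orientation. The complex lines form a deformation retract of the space of oriented symplectic planes in $\C^n$, because
\[
U(n)/(U(1)\times U(n-1))\longrightarrow Sp(2n,\R)/(Sp(2,\R)\times Sp(2n-2,\R))
\]
is a homotopy equivalence. Hence the two conditions on $\phi_1$ define weakly equivalent spaces of bundle maps. Evaluation at $t=1$ is a fibration, and the claim follows.

The left map therefore has the connectivity that Theorem~\ref{thm: main} gives for the top map. It is equivariant for the group of orientation preserving diffeomorphisms of $X$. The space of all embeddings is a principal bundle over the space of oriented submanifolds. Restricting it, we see that $\Hol_P\to\calH$ and $\Emb^\omega\to\calS$ are principal bundles for this group. The theorem follows by passing to homotopy orbits, as in Section~\ref{sec: comparison}.
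\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} G. Arone and V. Turchin, On the rational homology of high-dimensional analogues of spaces of long knots. \emph{Geom. Topol.} 18 (2014), 1261--1322.
\bibitem{AumonierH} A. Aumonier, An h-principle for complements of discriminants. Preprint, 2021.
\bibitem{AumonierMaps} A. Aumonier, The topology of spaces of holomorphic maps to projective space. Preprint, 2024.
\bibitem{BD} A. Beilinson and V. Drinfeld, \emph{Chiral algebras}. Amer. Math. Soc. Colloq. Publ. 51, 2004.
\bibitem{Cox} D. Cox, The homogeneous coordinate ring of a toric variety. \emph{J. Algebraic Geom.} 4 (1995), 17--50.
\bibitem{DT} R. Das and P. Tosteson, Homology of spaces of curves on blowups. Preprint, 2024.
\bibitem{vdDM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures. \emph{Duke Math. J.} 84 (1996), 497--540.
\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the h-principle}. Grad. Stud. Math. 48, Amer. Math. Soc., 2002.
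\bibitem{GRW} S. Galatius and O. Randal-Williams, Homological stability for moduli spaces of high dimensional manifolds. I. \emph{J. Amer. Math. Soc.} 31 (2018), 215--264.
\bibitem{Grauert} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds. \emph{Ann. of Math.} 68 (1958), 460--472.
\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}. Springer, 1986.
\bibitem{Guest} M. Guest, The topology of the space of rational curves on a toric variety. \emph{Acta Math.} 174 (1995), 119--145.
\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}. Springer, 1990.
\bibitem{Mostovoy} J. Mostovoy, Spaces of rational maps and the Stone--Weierstrass theorem. \emph{Topology} 45 (2006), 281--293; and Truncated simplicial resolutions and spaces of rational maps. \emph{Q. J. Math.} 63 (2012), 181--187.
\bibitem{Nguyen} N. H. Nguyen, \emph{Whitney theorems and Lefschetz pencils over finite fields}. Ph.D. thesis, University of California, Berkeley, 2005.
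\bibitem{Palais} R. Palais, Homotopy theory of infinite dimensional manifolds. \emph{Topology} 5 (1966), 1--16.
\bibitem{Pirashvili} T. Pirashvili, Dold--Kan type theorem for $\Gamma$-groups. \emph{Math. Ann.} 318 (2000), 277--298.
\bibitem{Poonen} B. Poonen, Bertini theorems over finite fields. \emph{Ann. of Math.} 160 (2004), 1099--1127.
\bibitem{Segal} G. Segal, The topology of spaces of rational functions. \emph{Acta Math.} 143 (1979), 39--72.
\bibitem{SiebertTian} B. Siebert and G. Tian, On the holomorphicity of genus two Lefschetz fibrations. \emph{Ann. of Math.} 161 (2005), 959--1020.
\bibitem{Vassiliev} V. Vassiliev, \emph{Complements of discriminants of smooth maps: topology and applications}. Transl. Math. Monogr. 98, Amer. Math. Soc., 1992.
\bibitem{VassilievPoly} V. Vassiliev, On spaces of polynomial knots. \emph{Sb. Math.} 187 (1996), 193--213.
\bibitem{WeissEmb} M. Weiss, Embeddings from the point of view of immersion theory. I. \emph{Geom. Topol.} 3 (1999), 67--101.
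\bibitem{WeissHomol} M. Weiss, Homology of spaces of smooth embeddings. \emph{Q. J. Math.} 55 (2004), 499--504.
\end{thebibliography}
\end{document}
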